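\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}_{\mathrm{fin}}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Qc}{\mathcal{Q}}
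\newcommand{\Lc}{\mathcal{L}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Ak}{\mathfrak{A}}
\newcommand{\Pk}{\mathfrak{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\smat}[4]{\left(\begin{smallmatrix} #1 & #2\\ #3 & #4 \end{smallmatrix}\right)}

\begin{document}
\title[Mock modular forms with exotic shadows]{Mock modular forms with exotic shadows of weight one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duke and Li predicted that the Fourier coefficients of weight one mock modular forms are linear forms in logarithms of algebraic numbers. The prediction reduces to the coefficients of prime index. We determine these coefficients, up to algebraic multiples of the logarithm of a unit, on a set of primes of density $\frac13$ for every tetrahedral newform, and of density $\frac5{12}$ for every octahedral newform with totally real cubic resolvent. It follows that no mock modular form with such a shadow has integral, or even algebraic, coefficients. The proof uses a family of mock theta functions attached to cubic forms.
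\end{abstract}
\maketitle

\section{Introduction}

Mock modular forms with integral Fourier coefficients are scarce. The main examples go back to Ramanujan, and Zwegers \cite{Zw02} showed that their shadows are unary theta functions. Li and Schwagenscheidt \cite{LS22} proved that every unary theta function of weight $\frac12$ or $\frac32$ has a mock modular preimage with absolutely bounded denominators. One of their applications concerns weight one, where the shadow carries an Artin representation.

In this weight, Duke and Li \cite{DL15} predicted that the coefficients are linear forms in logarithms of algebraic numbers from the field cut out by the adjoint representation. This is known when the shadow is dihedral. See \cite{DL15, Eh17, Vi19} for imaginary quadratic fields and \cite{CL20, LS22} for real quadratic fields. All of these proofs use that the shadow is a binary theta series. The other newforms are called exotic, and have projective image $A_4$, $S_4$ or $A_5$. For them there is numerical evidence \cite{DL15}, but we know of no published evaluation of a coefficient of prime index.

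In this article we evaluate infinitely many such coefficients. Let $f=\sum a(n)q^n\in S_1(N,\chi_f)$ be a newform with Artin representation $\varrho$, and put $f^c:=\sum\overline{a(n)}q^n$. We assume that the projective image of $\varrho$ is $A_4$ or $S_4$, and that the cubic field $L$ fixed by a Sylow $2$-subgroup is totally real. The second condition always holds for $A_4$. Choose a cyclic subgroup of index two in the Sylow subgroup, and let $M/L$ be the corresponding quadratic extension, with conjugation $x\mapsto x'$. Then the restriction $\varrho_L$ is induced from a ray class character $\varphi$ of $M$.

The sextic field $M$ has two real embeddings $x\mapsto x_\pm$, which lie over the same place of $L$. The character $\varphi$ is odd at exactly one of them, and we label this one by $+$. The units of $M$ of relative norm one are $\pm\varepsilon^{\Zb}$, where we take $\varepsilon=\varepsilon_+>1$.

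A formal argument (Proposition \ref{prop:normal}) gives a mock modular form $\sum c(n)q^n$ with shadow $f^c$ such that $c(1)=0$ and
\begin{equation}\label{eq:rec}
c(pn)+\chi_f(p)c(n/p)\equiv a(p)c(n)+c(p)a(n) \pmod{\Qbar\log\varepsilon}
\end{equation}
for all $n\ge1$ and all primes $p\nmid N$. So away from the level, the prediction is a statement about the numbers $c(p)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $p\nmid 2N$ be a prime that has a prime factor $\Pk$ of degree one in $M$, and write $\Pk^h=(x)$ with $h\ge1$. Then
\[
c(p)\equiv\frac{\varphi(\Pk)-\varphi(\Pk')}{h}\,\log\left|\frac{x_+}{x_-}\right|\pmod{\Qbar\log\varepsilon}.
\]
\end{thm}

\begin{rmk}
The theorem covers the odd primes whose Frobenius in the projective image is trivial, a double transposition or a $4$-cycle. They have density $\frac13$ for $A_4$ and $\frac5{12}$ for $S_4$. The formula has the same shape as that of Charollois and Li \cite{CL20}, with $M/L$ in place of a real quadratic field, although $f$ is not a theta series.
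\end{rmk}

\begin{rmk}\label{rmk:limits}
We do not prove the full prediction. Our method says nothing about $c(p)$ when the Frobenius is a $3$-cycle or a transposition. It also does not apply to icosahedral forms, or to octahedral forms whose cubic resolvent has a complex place, such as the example of level $283$ in \cite{DL15}.
\end{rmk}

Together with Baker's theorem, the formula shows that the integrality found in \cite{LS22} has no analogue for these shadows. Let $\mathcal S(f^c)$ be the span of all $\GL_2^+(\Qb)$-translates of all twists of $f^c$.

\begin{cor}\label{cor:trans}
Consider a mock modular form of weight one on a congruence subgroup, whose shadow is holomorphic and not orthogonal to $\mathcal S(f^c)$. Then its Fourier coefficients span an infinite dimensional vector space over $\Qbar$. In particular, infinitely many of them are transcendental.
\end{cor}

Over $L$ the form $f$ becomes a theta series. The difficulty is to show that base change preserves mock modular forms modulo algebraic numbers. For this we use a theta function with a cubic phase. For $x\in\Cb^3$ put $x^\#:=(x_2x_3,x_1x_3,x_1x_2)$. For $\tau=u+iy\in\Hb^3$ and a Schwartz function $\phi$ on the finite adeles of $\Qb\oplus L$, define the $(0,1)$-form
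\begin{equation}\label{eq:thetaL}
\begin{split}
\Theta_L(\phi):=\sum_{(c,x)\in\Qb\oplus L}\phi(c,x)\,&\ebf\big(-c^2\Nm\tau-c\Tr(\tau^\#x)-\Tr(\tau x^\#)\big)\\
&\times\db\erf\Big(\sqrt{\pi\Nm y}\,\Big(\Tr\frac{cu+x}{y}+ic\Big)\Big),
\end{split}
\end{equation}
where $\ebf(z):=e^{2\pi iz}$. It is closed and modular of parallel weight one. Our second result says that it behaves like the shadow of a mock theta function.

\begin{thm}\label{thm:cubic}
Let $L$ be any totally real cubic field, and let $\phi$ have algebraic values. For every $\tau_0\in\Hb^3$ there are a holomorphic Hilbert modular form $h$ with algebraic coefficients and $h(\tau_0)\ne0$, and a smooth modular form $G$ with $\db G=h\,\Theta_L(\phi)$, such that $G$ has algebraic holomorphic part in the sense of Section \ref{subsec:hol}.
\end{thm}

To prove Theorem \ref{thm:cubic}, we multiply $\Theta_L(\phi)$ by a unary theta function. The product extends to the Siegel upper half-space of genus three, where the modularity theorem of Bruinier and Raum \cite{BR15} for formal Fourier--Jacobi series applies. Enlarging a domain by means of an auxiliary theta function is an idea of Borcherds \cite{Bo98}, used in \cite{Vi19, Eh17, LS22}.

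For Theorem \ref{thm:main}, we show that $\Theta_L(\phi)$ and a Poincar\'e series on $\Hb$ share many Fourier coefficients. After applying Hecke operators, $\Theta_L(\phi)$ becomes cohomologous to a theta function of $M/L$. We then compute the Fourier coefficients of a primitive of the difference as $y\to\infty$ and as $y\to0$. The first limit is algebraic, and the second compares $c(n)$ with logarithms.

The Weil representation of $\Sp_8$ that underlies \eqref{eq:thetaL} was used for cubic base change of cusp forms by Mao and Rallis \cite{MR00}; see also \cite{Ka90}. The comparison of its Fourier coefficients with Kloosterman sums is their idea. The way in which logarithms arise from orbits of units follows \cite{CL20}.

Section \ref{sec:prelim} collects the facts we need on weight one forms and defines holomorphic parts. In Section \ref{sec:theta} we study quadratic and cubic theta functions, and in Section \ref{sec:proofcubic} we prove Theorem \ref{thm:cubic}. The Fourier coefficients of $\Theta_L(\phi)$ are computed in Section \ref{sec:fourier}. Section \ref{sec:proofmain} contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:trans}.

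\section{Preliminaries}\label{sec:prelim}

The word modular always refers to some congruence subgroup. Weakly holomorphic elliptic modular forms, weakly holomorphic Jacobi forms and holomorphic Hilbert modular forms are spanned by forms with algebraic coefficients at all cusps (see \cite{Sh00}; for Jacobi forms use the theta decomposition). Hence a $\Qbar$-linear map $\Lc:\Cb\to\Qbar$, applied to Fourier coefficients, preserves these spaces and commutes with the modular group.

\subsection{Artin representations}
A self-twist of a representation $\sigma$ is a character $\chi$ with $\sigma\otimes\chi\cong\sigma$.

\begin{lemma}\label{lem:artin}
Let $\sigma$ be an irreducible two-dimensional Artin representation of a number field, and let $\nf$ be an ideal divisible by the conductors of its self-twists.
\begin{enumerate}
\item Let $\sigma'$ be a two-dimensional Artin representation that is not a twist of $\sigma$. Then the traces of $\sigma$ and $\sigma'$ differ at infinitely many primes $(\varpi)$ of degree one with $\varpi\gg0$ and $\varpi\equiv1\bmod\nf$.
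\item A narrow ray class modulo $\nf$ on which all self-twists are trivial contains infinitely many primes of degree one at which $\sigma$ has non-zero trace.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then $\sigma$ and $\sigma'$ are isomorphic over the ray class field, by Chebotarev's theorem. The ray class group acts on the space of homomorphisms between these restrictions, and an eigenvector identifies $\sigma'$ with a twist of $\sigma$. For (2), the mean value of $|\tr\sigma|^2$ on a ray class is the sum of the values of the self-twists on that class.
\end{proof}

Let $\chi_M$ be the quadratic character of $M/L$. It occurs in $\Ad\varrho_L$, and $\Ad\varrho$ is irreducible, so
\begin{equation}\label{eq:ad}
\Ad\varrho\cong\Ind_L^\Qb\chi_M .
\end{equation}
If a representation $\sigma$ over $\Qb$ becomes a twist of $\varrho_L$ over $L$, then \eqref{eq:ad} and Frobenius reciprocity give $\Ad\sigma\cong\Ad\varrho$. Hence $\sigma$ is a twist of $\varrho$.

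The non-trivial self-twists of $\varrho_L$ are the three quadratic characters of the Klein four-group in the tetrahedral case, and $\chi_M$ alone in the octahedral case. Each of them is trivial on exactly one of the three double transpositions. The complex conjugations at the three places of $L$ are these double transpositions. We number the places so that $M$ is real over the first. We write
\[
a_L(\af):=\sum_{\Nm_{M/L}\Ak=\af}\varphi(\Ak).
\]
If $a_L(\af)\neq0$ and $\af$ is prime to $N$, then every self-twist of $\varrho_L$ is trivial on $\af$.

\subsection{Harmonic Maass forms of weight one}
A harmonic Maass form $H$ of weight one with cuspidal shadow $\xi_1H=\sum b(n)q^n$ has an expansion
\begin{equation}\label{eq:hmf}
H(\tau)=\sum_{n\gg-\infty}c_H(n)q^n-\sum_{n>0}\overline{b(n)}\,\Gamma(0,4\pi nv)q^{-n},\qquad v=\Im\tau.
\end{equation}
Its principal part consists of the terms $c_H(n)q^n$ with $n<0$ at all cusps. For a cusp form $g$, the Petersson product $(g,\xi_1H)$ is the pairing of this principal part with the coefficients of $g$, and every principal part occurs \cite[Section 3]{BF04}. By the remark on $\Lc$ above, a weakly holomorphic form with algebraic principal part is the sum of a form with algebraic coefficients and a holomorphic form.

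\begin{prop}\label{prop:normal}
There is a harmonic Maass form $\tilde f$ of level $N$ and character $\chi_f$ with shadow $f^c$, such that $\tilde f/\log\varepsilon$ has algebraic principal part and the coefficients $c(n):=c_{\tilde f}(n)$ satisfy $c(1)=0$ and \eqref{eq:rec}.
\end{prop}

\begin{proof}
By the Rankin--Selberg method, $(f,f)$ is an algebraic multiple of $\pi^{-2}L(1,\Ad\varrho)$. So \eqref{eq:ad} and the class number formula give $(f,f)\in\Qbar^\times\log\varepsilon$. The functional $g\mapsto(g,f^c)/(f,f)$ is algebraic on cusp forms with algebraic coefficients, so it is represented by an algebraic principal part. This gives a form $\tilde f_0$ with the required shadow and principal part.

Choose a polynomial over $\Qbar$ in the $T_p$ with $p\nmid N$ that projects $M_1(N,\chi_f)$ onto $\Cb f$, and apply it to $\tilde f_0$. For the resulting form $\tilde f$, the weakly holomorphic form $(T_p-a(p))\tilde f$ is congruent to a multiple of $f$ modulo $\Qbar\log\varepsilon$. Subtract a multiple of $f$ to make $c(1)=0$. The first coefficient then shows that this multiple is $c(p)f$.
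\end{proof}

Regard $a(p^k)$ as a polynomial in $a(p)$, with $\chi_f(p)$ fixed, and let $\dot a(p^k)$ be its derivative. For coprime $m,n$ and $p$ prime to $N$, induction on \eqref{eq:rec} gives
\begin{equation}\label{eq:leibniz}
c(mn)\equiv a(m)c(n)+a(n)c(m),\qquad c(p^k)\equiv\dot a(p^k)c(p)\pmod{\Qbar\log\varepsilon}.
\end{equation}

Let $S$ be a finite set of primes. For an element $\nu$ of a number field, $\nu^S$ denotes the part of the ideal $(\nu)$ prime to $S$. Over $\Qb$ we identify it with its positive generator. For a compact open set $U\subset\Qb_S^\times$, let $H_U$ be the part of the Fourier expansion of $H$ with indices in $U$. It is a $\Qbar$-linear combination of rational translates of $H$.

If $g\in\mathcal S(f^c)$ and $f$ have level supported on $S$, then the coefficients of $g$ have the form $\overline{w(-n)a(n^S)}$, with $w$ locally constant on $\Qb_S^\times$. Suppose that $w$ has the constant value $w_0$ on a set $U\subset r\Zb_S^\times$, where $r>0$ is an $S$-unit. Then by \eqref{eq:hmf},
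\begin{equation}\label{eq:sieve}
\xi_1H=g\quad\Longrightarrow\quad H_U-w_0\tilde f(r\tau)_U\ \text{ is weakly holomorphic.}
\end{equation}

\subsection{Holomorphic parts}\label{subsec:hol}
Let $Z=X+iY$ vary in $\Hb^d$, in the Siegel upper half-space $\Hb_3$, or in $\Hb\times\Cb^2$. A smooth function $G$ that is periodic in $X$ has an expansion
\[
G=\sum_TG_T(Y)\,\ebf(T\cdot Z).
\]
We expand a periodic $(0,1)$-form as $\gamma=\sum_T\gamma_T^{0,1}\,\ebf(T\cdot Z)$, where $\gamma_T$ is a $1$-form in $Y$. Thus $\db G=\gamma$ means that $dG_T=\gamma_T$ for all $T$.

A direction is any $Y>0$ for $\Hb^d$ and $\Hb_3$, and the vector $Y=(1,0)$ for $\Hb\times\Cb^2$. We call $\gamma$ \emph{tame} if for every direction $Y$ and every $B>0$ there is $t_0$ with
\begin{equation}\label{eq:tame}
\sum_{T\cdot Y\le B}(1+|T|)^Be^{-B\,T\cdot Y}\int_{\{tY:\,t\ge t_0\}}|\gamma_T|<\infty .
\end{equation}
Suppose that $\db G$ is tame. The numbers $G_T(t_0Y)e^{-2\pi t_0T\cdot Y}$ decay rapidly in $T$. So for large $t_0$, the bound \eqref{eq:tame} also holds with $\sup_{t\ge t_0}|G_T(tY)|$ in place of the integral. The limits $G_T(\infty Y):=\lim_{t\to\infty}G_T(tY)$ exist, and we call the formal series
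\[
G^Y:=\sum_TG_T(\infty Y)\,\ebf(T\cdot Z)
\]
the \emph{holomorphic part} of $G$ in the direction $Y$. It need not converge. We say that $G$ has \emph{algebraic holomorphic part} if, for every direction $Y$, the coefficients of $G^Y$ are algebraic and only finitely many of them are non-zero in each half-space $T\cdot Y\le B$.

A holomorphic modular or Jacobi form $h$ has polynomially bounded coefficients, supported on $|T|\ll1+T\cdot Y$. So multiplication by $h$ preserves tameness, and $(hG)^Y=hG^Y$ by dominated convergence. In the same way, tameness and holomorphic parts are compatible with restriction along a modular embedding $\Hb^3\to\Hb_3$.

We say that a tame modular $(0,1)$-form $\gamma$ on $\Hb^3$ is \emph{of algebraic type} if the conclusion of Theorem \ref{thm:cubic} holds for it. Squaring $h$ if necessary, we may take $h$ of integral parallel weight. The forms of algebraic type and given weight form a $\Qbar$-vector space. It is stable under the substitutions $\tau\mapsto a\tau+b$ with $a,b\in L$ and $a\gg0$.

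\begin{lemma}\label{lem:exact}
Let $G$ be a smooth Hilbert modular form of parallel weight one, and suppose that $\db G$ is of algebraic type. Let $Y$ be a direction for which $\nu\mapsto\nu\cdot Y$ is injective on $L$. Then there is a holomorphic form $b$ of weight one such that $G^Y-b$ has algebraic coefficients.
\end{lemma}

\begin{proof}
Write $h_i\db G=\db G_i$, where the $h_i$ have no common zero and the $G_i$ have algebraic holomorphic part. The forms $H_i:=h_iG-G_i$ are holomorphic, also at the cusps by the Koecher principle. Moreover $h_jH_i-h_iH_j=h_iG_j-h_jG_i$ has algebraic coefficients.

Choose $\Lc$ with $\Lc(1)=1$. Then $b:=(H_i-\Lc H_i)/h_i$ does not depend on $i$, so it is holomorphic. We have $h_i(G^Y-b)=G_i^Y+\Lc H_i$. Up to a monomial, $h_i=1-h'$ with $h'$ supported on $\nu\cdot Y>0$, and $\sum|h'_\nu|e^{-B\nu\cdot Y}<1$ for large $B$. So \eqref{eq:tame} allows us to multiply by the geometric series for $h_i^{-1}$. Each coefficient of the product is a finite sum of algebraic numbers.
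\end{proof}

\subsection{Spectral theory in weight one}
Let $F$ be $\Qb$ or $L$, of degree $d$. We call a form of parallel weight one on $\Hb^d$ \emph{$L^2$-smooth} if it is square-integrable together with all its images under raising and lowering operators. The \emph{mean} of a function $g$ of $y\in(0,1]$ is $\lim_{T\to\infty}\frac1T\int_0^Tg(e^{-t})\,dt$.

\begin{lemma}\label{lem:mean}
Let $G$ be $L^2$-smooth and $\nu\in F^\times$. Then $G_\nu(y)$ is bounded on $(0,1]^d$. Taking its mean in $y_1,\dots,y_d$ successively gives the $\nu$-th coefficient of the orthogonal projection of $G$ to the holomorphic cusp forms.
\end{lemma}

\begin{proof}
Expand $(\Nm y)^{1/2}G$ in joint eigenfunctions $e$ of the partial Laplacians, including Eisenstein series. Let $\Lambda_j$ be the lowering operator in $\tau_j$, and write $\Lambda_j^*\Lambda_je=t_j^2e$ with $t_j$ real. For $I\subset\{j:t_j\ne0\}$ the functions $e_I:=\prod_{j\in I}t_j^{-1}\Lambda_je$ are again normalized eigenfunctions. Let $g_I(y)(\Nm y)^{1/2}$ be the coefficient of $\ebf(\nu\cdot u)$ in $e_I$. For $j\notin I$ with $t_j\neq0$ we have
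\[
y_j\partial_jg_I=t_jg_{I\cup j}-2\pi\nu_jy_jg_I,\qquad y_j\partial_jg_{I\cup j}=-t_jg_I+2\pi\nu_jy_jg_{I\cup j},
\]
and for $t_j=0$ we have $\partial_jg_I=-2\pi\nu_jg_I$.

Hence on $(0,1]^d$ the sum $\sum_I|g_I|^2$ is bounded by its value at $(1,\dots,1)$ times a constant that depends only on $\nu$. The spectral coefficients of $G$ decay rapidly, so the local Weyl law shows that the spectral expansion of $G_\nu$ converges absolutely and uniformly on $(0,1]^d$. If $t_j\ne0$, the second equation shows that $g_\emptyset$ has mean zero in $y_j$. The condition $t=0$ has measure zero in the continuous spectrum, and in the discrete spectrum it singles out the holomorphic cusp forms.
\end{proof}

Let $\Gamma(\nf)\subset\GL_2(\Oc_F)$ be the group of matrices that are congruent to $1$ modulo $\nf$ and have totally positive determinant. For a prime element $\varpi\gg0$ with $\varpi\equiv1\bmod\nf$, the Hecke operator
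\[
T_\varpi G:=G(\varpi\tau)+\frac1{\Nm\varpi}\sum_{b\in\nf/\varpi\nf}G\Big(\frac{\tau+b}\varpi\Big)
\]
acts on functions and $(0,1)$-forms of weight one for $\Gamma(\nf)$. It preserves algebraic type. For $\varpi$ prime to $\nu$ and to the different we have
\begin{equation}\label{eq:hecke}
(T_\varpi G)_\nu(y)=G_{\nu\varpi}(y/\varpi).
\end{equation}

\begin{lemma}\label{lem:hodge}
Let $\gamma$ be a closed $L^2$-smooth $(0,1)$-form of weight one for $\Gamma(\nf)$. Then $(T_\varpi-2)\gamma=\gamma_0+\db G$, where $\gamma_0$ is a harmonic cusp form and $G$ is $L^2$-smooth.
\end{lemma}

\begin{proof}
The Dolbeault Laplacian $\Box$ acts by a fixed multiple of $\sum t_j^2$. On the discrete spectrum its non-zero eigenvalues are bounded away from zero, and its kernel is cuspidal. On the continuous spectrum $T_\varpi$ acts by $2\cos(\sum t_j\log\varpi_j)$, since $\varpi\equiv1\bmod\nf$. So $(T_\varpi-2)\Box^{-1}$ is bounded on the complement of the kernel. Take $G=\db^*\Box^{-1}(T_\varpi-2)\gamma$.
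\end{proof}

A harmonic cusp form $\gamma_0$ has Fourier coefficients
\begin{equation}\label{eq:harm}
\gamma_{0,\nu}=b(\nu)\,e^{4\pi\nu_jy_j}\,\frac{dy_j}{y_j},
\end{equation}
supported on those $\nu$ that are negative at exactly one place $j$. We call the $b(\nu)$ its coefficients. These forms lie in the automorphic representations generated by holomorphic cusp forms of weight one. So their systems of Hecke eigenvalues are traces of Artin representations \cite{DS74, RT83}.

\section{Theta functions}\label{sec:theta}

\subsection{Theta functions of signature $(n-1,1)$}
Let $F$ be $\Qb$ or $L$. Let $(V,Q)$ be a quadratic space over $F$ that has signature $(n-1,1)$ at the first place and is positive definite at the others. If $F=\Qb$, we also allow an elliptic variable $\zeta\in V_0\otimes\Cb$, where $V_0\subset V$ is a positive definite subspace. Otherwise we put $V_0=0$. For a vector $z$ at the first place with $(z,z)=-1$ and a finite adelic Schwartz function $\phi$, put
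\begin{gather*}
E_z(\lambda):=\erf\big(\sqrt{2\pi y_1}\,(\lambda+\Im\zeta/y_1,z)\big),\\
\Theta_z(\phi):=\sum_{\lambda\in V}\phi(\lambda)\,\ebf\big(\Tr Q(\lambda)\tau+(\lambda,\zeta)\big)\,\db E_z(\lambda).
\end{gather*}
For $z,z'$ in the same negative cone, define $\Theta_{z,z'}(\phi)$ by the same sum with $E_z-E_{z'}$ in place of $\db E_z$.

These are the theta functions of Zwegers \cite{Zw02}. They are modular, or Jacobi, forms of weight $n/2$, and they transform through the Weil representation acting on $\phi$. Over $L$ this follows as over $\Qb$, because $\Theta_z$ and the derivative of $\Theta_{z,z'}$ in $z$ are Siegel theta functions with linear polynomials. For the same reason they decay rapidly at all cusps if $V$ is anisotropic.

If $\Tr Q(\lambda)Y\le B$, then $|\lambda|^2\ll1+(\lambda,z)^2$. So $\Theta_z(\phi)$ is tame. The holomorphic part of $\Theta_{z,z'}(\phi)$ is obtained by replacing $E_z(\lambda)$ with $\sgn(\lambda,z)$. Where the two signs differ we have $\Tr Q(\lambda)Y\gg|\lambda|^2$. So $\Theta_{z,z'}(\phi)$ has algebraic holomorphic part whenever $\phi$ has algebraic values.

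\begin{prop}\label{prop:zwegers}
There is a totally positive definite space $P$ over $F$ with the following property. For every $\Qbar$-valued Schwartz function $\phi$ for $V\oplus P$, the form $\Theta_z(\phi)$ is the image under $\db$ of a finite sum of functions $\Theta_{z,z'}(\phi')$ with $\Qbar$-valued $\phi'$. The same $P$ can be used for finitely many subspaces $V_0$.
\end{prop}

\begin{proof}
Choose $e\in V$ orthogonal to $V_0$ with $Q(e)_1<0$. Choose totally positive $a_0=1,a_1,\dots,a_s$ such that at each prime where $Q(e)$ is not a unit, some $a_j$ has valuation one. Let $P$ be the orthogonal sum of copies of $E_8\otimes F$, with the forms scaled by the $a_j$. Let $\Lambda$ be the sum of a lattice in $V$ and the lattices $E_8\otimes\Oc_F$. We may assume that $\phi$ is the characteristic function of a coset $\lambda+m\Lambda$.

Let $V'$ be the orthogonal complement of $V_0$ in $V\oplus P$, and let $K\subset\SO(V')(\Af)$ be the stabilizer of $\phi$. Locally $E_8$ is a sum of four hyperbolic planes, and the orthogonal complement of any vector in it still splits off a hyperbolic plane. Products of two reflections in such planes belong to $K$. Hence the spinor norms of $K$ contain all local units and all $a_j$, and therefore $Q(e)$.

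Let $g_0$ be the product of the reflections in $e$ and in a root of the unscaled $E_8$. It has spinor norm $Q(e)$, and it interchanges the two negative cones. By strong approximation there is $g_1\in\mathrm{Spin}(V')(F)$ with $g:=g_1^{-1}g_0\in K$. This element also interchanges the cones. Thus $\Theta_z(\phi)=\Theta_{gz}(\phi)=-\Theta_{-gz}(\phi)$, and
\[
2\Theta_z(\phi)=\db\,\Theta_{z,-gz}(\phi).
\]
For the last claim, enlarge the list of the $a_j$.
\end{proof}

Note that $\Theta_z(\phi_V\otimes\phi_P)=\Theta_z(\phi_V)\theta_P(\phi_P)$, and that the holomorphic theta functions $\theta_P(\phi_P)$ have no common zero. So for $F=L$ and $\Qbar$-valued $\phi_V$, the form $\Theta_z(\phi_V)$ is of algebraic type.

\subsection{Cubic theta functions}
Let $J$ be the space of symmetric $3\times3$ matrices, with the pairing $x\cdot w=\tr(xw)$ and the adjugate $x^\#$. For $Z=X+iY\in\Hb_3$ and $(c,x)\in\Rb\oplus J(\Rb)$, put
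\begin{gather*}
\Qc(Z;c,x):=c^2\det Z+c\,Z^\#\cdot x+Z\cdot x^\#,\\
\kappa:=\sqrt{\det Y}\,\big(Y^{-1}\cdot(cX+x)+ic\big),\\
\Psi(Z;c,x):=\ebf(-\Qc)\,\db\erf(\sqrt\pi\kappa)=2\,\ebf(-\Qc)\,e^{-\pi\kappa^2}\,\db\kappa .
\end{gather*}
We have $c\Qc=\det(cZ+x)-\det x$, and $\Psi$ is $\db$-closed. A direct computation at $Z=iI$, together with \eqref{eq:parabolic} below, gives
\begin{equation}\label{eq:gauss}
\big|\ebf(-\Qc)e^{-\pi\kappa^2}\big|=e^{-\pi(c^2\det Y+w\cdot w)},\qquad w:=\sqrt{\det Y}\;Y^{-1/2}(cX+x)Y^{-1/2}.
\end{equation}
So the series $\Theta_J(\phi):=\sum_{(c,x)\in\Qb\oplus J(\Qb)}\phi(c,x)\Psi(Z;c,x)$ converges. We write $x=\smat{x_1}{\mu^t}{\mu}{\hat x}$ with a $2\times 2$ block $\hat x$, and $x_1,x_2,x_3$ for the diagonal entries.

Let $W=\Qb\oplus J\oplus J\oplus\Qb$ be the $14$-dimensional symplectic representation of $\Sp_6$ spanned by the vectors $(1,Z,Z^\#,\det Z)$. Let $\omega$ be the pullback of its Weil representation to $\Mp_6$, in the Schr\"odinger model on $\Qb\oplus J$. The translation by $B$ and the map $Z\mapsto AZA^t$ with $\det A>0$ send a function $g(c,x)$ to
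\begin{equation}\label{eq:parabolic}
\ebf(-\Qc(B;c,x))\,g(c,x+cB),\qquad (\det A)^{3/2}g\big(c\det A,\ (\det A)A^{-1}xA^{-t}\big).
\end{equation}
Under $\SL_2\times\Sp_4$ we have $W=(\mathbf 2\otimes\mathbf 5)\oplus\mathbf 4$. Accordingly, the copy of $\SL_2$ that acts on $Z_{11}$ acts linearly on the row vector $(c,x_1)$, trivially on $\mu$, and on $\hat x$ through the Weil representation of the quadratic form $-\det\hat x$.

\begin{prop}\label{prop:modular}
We have $\Psi|_{3/2}\,g=\omega(g)\Psi$ for $g\in\Mp_6(\Rb)$. Hence $\Theta_J(\phi)$ is a closed modular $(0,1)$-form of weight $\frac32$ and moderate growth, on which $\Mp_6(\Zb)$ acts through the Weil representation on $\phi$.
\end{prop}

\begin{proof}
For the elements in \eqref{eq:parabolic} this follows from the definitions. The stabilizer $\mathrm U(3)$ of $iI$ is generated by $\SO(3)$ and the group $\SO(2)$ in the above copy of $\SL_2$. So it remains to check the $\SO(2)$-weights at $Z=iI$.

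There $\ebf(-\Qc)e^{-\pi\kappa^2}=e^{-\pi(c^2+x\cdot x)}$, which has weight $\frac12$. Up to constants, the derivatives of $\kappa$ with respect to $\bar Z_{11}$, $\bar Z_{22}$, $\bar Z_{33}$ and $\bar Z_{jk}$ for $j\neq k$ are
\[
(x_2+x_3)-(x_1+ic),\quad (x_1-ic)-(x_2-x_3),\quad (x_1-ic)+(x_2-x_3),\quad x_{jk}.
\]
Multiplying the Gaussian by $x_2+x_3$ or $x_1+ic$ lowers its weight by one. The factors $x_1-ic$, $x_2-x_3$ and $x_{23}$ raise it by one, and $x_{12}$ and $x_{13}$ do not change it. So the coefficient of $d\bar Z_{11}$ has weight $-\frac12$, those of $d\bar Z_{12}$ and $d\bar Z_{13}$ have weight $\frac12$, and the others have weight $\frac32$. These are the required weights. The second claim is the automorphy of theta series \cite{We64}.
\end{proof}

Let $L$ be a totally real cubic field of discriminant $D$. Let $A$ be $\sqrt D$ times the matrix of conjugates of an integral basis, ordered so that $\det A=D^2$. Then $AJ(\Qb)A^t$ consists of the symmetric matrices for which $(x_1,x_2,x_3)$ and $(x_{23},x_{13},x_{12})$ are the conjugates of two elements of $L$. So $\tau\mapsto A^{-1}\diag(\tau)A^{-t}$ is a modular embedding $\Hb^3\to\Hb_3$. By \eqref{eq:parabolic}, every product
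\begin{equation}\label{eq:restrict}
\Theta_L(\phi)\cdot\sum_{\lambda\in L}\phi'(\lambda)\,\ebf(\Tr\lambda^2\tau)
\end{equation}
is the pullback of some $\Theta_J(\phi'')$, and $\phi''$ is $\Qbar$-valued if $\phi$ and $\phi'$ are.

The two factors correspond to a decomposition of $W$ into $\SL_2(L)$-modules of dimensions $8$ and $6$. So $\Theta_L(\phi)$ has parallel weight one, and $\SL_2(L)$ acts on it through $\phi$. Since $\Psi$ is odd in $(c,x)$, there is no term with $(c,x)=0$. Hence \eqref{eq:gauss} shows that $\Theta_L(\phi)$ and its derivatives decay rapidly at all cusps.

\section{Proof of Theorem \ref{thm:cubic}}\label{sec:proofcubic}

Fix a finite dimensional space of Schwartz functions on $\Af\oplus J(\Af)$ that is stable under $\Mp_6(\Zb)$ and spanned by characteristic functions. Every Schwartz function lies in such a space. The group acts on it through a finite quotient, by matrices with algebraic entries. Let $\chi=\sum_{T>0}\chi(T)\ebf(T\cdot Z)$ be a cusp form for $\Sp_6(\Zb)$ with integral coefficients.

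The vector-valued form $\chi\Theta_J$ is closed and square-integrable. Its weight exceeds the canonical weight $4$, and the invariant metric is complete. By the $L^2$-estimate for $\db$ \cite[Chapter VIII]{De}, there is a smooth vector-valued modular form $\phi\mapsto G(\phi)$ with $\db G(\phi)=\chi\Theta_J(\phi)$. The forms $\chi$ have no common zero, and neither do the unary theta functions in \eqref{eq:restrict}. It is therefore enough to show that $\Theta_J$ is tame, and that $G$ has algebraic holomorphic part after a holomorphic form is subtracted.

In Steps 1 to 3 we let $\phi$ be integer-valued and write $G=G(\phi)$.

\smallskip\noindent\emph{Step 1: tameness.}
By \eqref{eq:gauss}, the terms of $\Theta_J(\phi)$ with $c\ne0$ contribute $O(e^{-\delta t^3})$ at $X+itY$, together with all derivatives. This holds for some $\delta>0$, locally uniformly in $Y$. The term $(0,x)$ contributes only to the index $-x^\#$, and for it
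\begin{equation}\label{eq:kappa}
\kappa(tY)=\sqrt t\,\kappa(Y),\qquad \kappa(Y)^2=w\cdot w+2x^\#\cdot Y .
\end{equation}
Its integral in \eqref{eq:tame} is at most $e^{-\pi t_0\kappa(Y)^2}$. So $\Theta_J(\phi)$ is tame. We also have
\begin{equation}\label{eq:dG}
dG_T=\sum_x\chi(T+x^\#)\,\phi(0,x)\,d\erf(\sqrt\pi\kappa)+(\text{terms with }c\ne0).
\end{equation}

\smallskip\noindent\emph{Step 2: a symmetric formal series.}
Integrate \eqref{eq:dG} along the segment from $tY$ to $tY'$, and let $t\to\infty$. Only those $x$ with $T+x^\#>0$ occur, and for them \eqref{eq:kappa} gives $\kappa^2\ge\delta|x|^2-O(1)$ on the segment from $Y$ to $Y'$. Hence
\[
G_T(\infty Y')-G_T(\infty Y)=\sum_x\chi(T+x^\#)\phi(0,x)\big(\sgn\kappa(Y')-\sgn\kappa(Y)\big),
\]
and the sum is finite. So the class $g(T)$ of $G_T(\infty Y)$ in $\Cb/\Zb$ does not depend on $Y$.

Suppose that $T$ is not positive semidefinite. Then there are $A_n$ in a given congruence subgroup of $\SL_3(\Zb)$ with $A_nTA_n^t\cdot Y\to-\infty$. By tameness, $g(T)=g(A_nTA_n^t)$ tends to zero. Thus $G_T(\infty Y)$ is an integer. By tameness again, only finitely many of these integers are non-zero in a half-space $T\cdot Y\le B$.

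Now let $\Lc:\Cb\to\Qbar$ be $\Qbar$-linear with $\Lc(1)=0$. The series $\Lc G^Y$ does not depend on $Y$, and it is supported on $T\ge0$. As $\phi$ varies, it transforms under the Siegel parabolic subgroup of $\Mp_6(\Zb)$ in the same way as $G$. Write $Z=\smat{\tau}{z^t}{z}{\hat Z}$. For a $2\times2$ matrix $m$, let $g_m(\phi)$ be the coefficient of $\ebf(m\cdot\hat Z)$ in $\Lc G^Y$. It is a formal series in $\tau$ and $z$.

\smallskip\noindent\emph{Step 3: the series $g_m$ are Jacobi forms.}
Put $y=\Im\tau$ and $v=\Im z$. Let $G_m(\tau,z;t)$ be the coefficient of $\ebf(m\cdot\hat Z)$ in $G$, taken at $\Im\hat Z=tI+vv^t/y$. The Jacobi group preserves this condition, so $G_m$ transforms like a Jacobi form for each $t$.

By \eqref{eq:gauss}, the terms of $\Theta_J$ with $(c,x_1)\ne0$ contribute $O(e^{-\delta t^2})$, together with all derivatives and locally uniformly in $(\tau,z)$. For $c=x_1=0$ we have
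\[
\kappa=\sqrt y\,\big(\tr\hat x-2\mu\cdot v/y\big),\qquad -\Qc=-\tau\det\hat x+(\hat x,\zeta)+(\mu\mu^t)^\#\cdot\hat Z .
\]
Here $(\ ,\ )$ is the bilinear form of $-\det$, and $\zeta=-(z\mu^t+\mu z^t)$. In particular, $\kappa$ does not depend on $t$. So $G_m$ converges as $t\to\infty$ to a smooth function $B(\phi)$ with the same transformation law, and
\begin{equation}\label{eq:dB}
\db B(\phi)=\sum_\mu\chi_{m-(\mu\mu^t)^\#}(\tau,z)\;\Theta_{z_0}(\phi_\mu)(\tau,\zeta).
\end{equation}
The sum is finite. The first factor is a Fourier--Jacobi coefficient of $\chi$. The second is a theta function for $-\det\hat x$, with $z_0=-I/\sqrt2$ and $\phi_\mu$ the restriction of $\phi$.

We claim that the coefficients of the holomorphic part of $B(\phi)$ are congruent to the $g(T)$ modulo $\Zb$. Integrate \eqref{eq:dG} along $\diag(y,t,t)$ for $t\ge y$, and let $y\to\infty$. The terms with $c\ne0$ contribute $o(1)$. For $c=0$ we have $\kappa=tx_1/\sqrt y+\sqrt y\tr\hat x$, so the other terms give
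\[
\sum_{x_1\ne0}\chi(T+x^\#)\phi(0,x)\big(\sgn x_1-\erf(\sqrt{\pi y}\tr x)\big).
\]
The condition $T+x^\#>0$ implies $x_1\hat x-\mu\mu^t+m^\#>0$. This leaves only finitely many $x$ with $x_1\ne0$ and $x_1\tr x\le0$. By \eqref{eq:kappa}, the remaining terms tend to zero in total. So the limit is an integer, as claimed.

Add a positive definite plane with elliptic variable $z$ to the quadratic space in \eqref{eq:dB}. Since $-\det\zeta\ge0$ for real $z$, the total elliptic variable $(\zeta,z)$ then ranges over a positive definite plane. So Proposition \ref{prop:zwegers} applies. It gives holomorphic Jacobi theta functions $h$ without common zero, and for each of them a Jacobi form $\Xi$ with $\db\,\Xi=h\,\db B(\phi)$. All $\Mp_2(\Zb)$-translates of $\Xi$ have algebraic holomorphic part.

The function $E:=hB(\phi)-\Xi$ is holomorphic. By the claim and Step 2, it is a weakly holomorphic Jacobi form. For $\gamma\in\Mp_2(\Zb)$ write $B(\phi)|\gamma=B(\phi^\gamma)$. Then
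\begin{equation}\label{eq:jacobi}
(\Lc E)|\gamma=\Lc(E|\gamma)=(h|\gamma)\,g_m(\phi^\gamma).
\end{equation}
Take $\gamma=1$ and $h$ with constant term $1$. This shows that $g_m(\phi)$ is the expansion of a meromorphic function, which equals $\Lc E/h$ for every $h$. So it is holomorphic, and \eqref{eq:jacobi} gives $g_m(\phi)|\gamma=g_m(\phi^\gamma)$. Together with Step 2, this shows that $g_m$ is a vector-valued holomorphic Jacobi form.

\smallskip\noindent\emph{Step 4: conclusion.}
Bruinier and Raum \cite{BR15} proved that a symmetric formal Fourier--Jacobi series is a Siegel modular form. Their theorem holds in integral and half-integral weight, in any cogenus, and for any representation of $\Mp_{2n}(\Zb)$, $n\geq2$, with finite image. Hence $\Lc G^Y$ is a Siegel modular form for every $\Lc$ as above.

Let $F_1,\dots,F_s$ be a basis of the forms of this weight and type that have algebraic coefficients. Subtract a complex linear combination of the $F_i$ from $G$, so that $G^Y$ vanishes at $s$ coefficients that determine such forms. Then $\Lc G^Y=0$ for all $\Lc$, so $G^Y$ has algebraic coefficients. By Step 2 this holds in every direction, and so does the finiteness condition. \qed

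\section{Fourier coefficients of cubic theta functions}\label{sec:fourier}

We begin with an identity of exponential sums of the kind that underlies \cite{MR00}.

\begin{lemma}\label{lem:kloost}
Let $\ell$ be an odd prime and $\Oc$ an unramified cubic \'etale $\Zb_\ell$-algebra. Let $\eta=\pm1$ be the Legendre symbol of its discriminant, and let $\psi$ be a primitive additive character modulo $\ell^k$. If $\nu\in\Oc$ and the group $\Oc/\nu\Oc$ is cyclic, then
\[
\sum_{x\in\Oc/\ell^k}\psi(\Nm x+\Tr\nu x)=\eta^k\ell^k\sum_{t\in(\Zb/\ell^k)^\times}\psi(t-t^{-1}\Nm\nu).
\]
\end{lemma}

\begin{proof}
Let $k=1$ and let $\nu$ be a unit. If $\Oc$ is split, summing over $x_1$ gives the identity. In general, substitute $x/\nu$ for $x$, and expand $\psi(\Nm x/\Nm\nu)$ in multiplicative characters on the units. The left side becomes a linear combination of the Gauss sums $\sum\chi(\Nm x)\psi(\Tr x)$ over the units, with coefficients that depend only on $\Nm\nu$. By the Hasse--Davenport relation, these Gauss sums are $\eta$ times their values in the split case.

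Let $k=1$ and let $\nu$ be a non-unit. Then $\Oc=\Zb_\ell\times\Oc'$ and $\nu\equiv(0,\nu')$ with a unit $\nu'$. Summing over the first coordinate leaves $\ell\sum\psi(\Tr\nu'x')$ over the non-units $x'$ of $\Oc'/\ell$. This equals $-\eta\ell$, as does the right side.

For $k\ge2$ we use stationary phase. The critical points are given by $x^\#=-\nu$ on the left and by $t^2=-\Nm\nu$ on the right. If $\nu$ is not a unit, there are none modulo $\ell$. Otherwise $t=-\Nm x$ is a bijection between them, and both critical values equal $2t$. At $x(1+y)$ and $t(1+s)$ the quadratic terms are $-t\Tr y^\#$ and $ts^2$. The form $-\Tr y^\#$ is the sum of a hyperbolic plane and $\langle\mathrm{disc}\,\Oc\rangle$. So the ratio of the two Gauss sums is $\eta^k\ell^k$.
\end{proof}

Let $S$ be a finite set of primes that contains $2$ and the primes dividing $N$. We call $\nu\in L^\times$ \emph{admissible} if $\nu^S$ is integral and $\Oc_L/\nu^S$ is cyclic. Then $a_L(\nu^S)=a((\Nm\nu)^S)$. Let $\psi=\prod\psi_\ell$ be the character of $\Af$ with $\psi(r)=\ebf(-r)$ for $r\in\Qb$. For $\eta=(\eta_2,\eta_3)\in\Rb_{>0}^2$ put
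\[
k_\eta(v):=\frac12\erfc\left(\sqrt\pi\,\frac{\eta_2\eta_3-v(\eta_2+\eta_3)}{\sqrt{v\eta_2\eta_3}}\right).
\]
This function decays rapidly as $v\to0$, and $1-k_\eta(v)=O(e^{-4\pi v})$ as $v\to\infty$.

Let $U\subset\Qb_S^\times$ be compact and open, and let $\lambda:\Qb_S^\times\to\Qbar$ be locally constant with compact support. Write $n(b)=\smat1b01$ and $w_c=\smat0{-1/c}c0$. We define a function $\Phi=\Phi_S\prod_{\ell\notin S}\Phi_\ell$ on $\SL_2(\Af)$ with $\Phi(n(b)g)=\psi(-b)\Phi(g)$. For $\ell\notin S$, the factor $\Phi_\ell$ is $1$ on $\SL_2(\Zb_\ell)$ and is supported on $n(\Qb_\ell)\SL_2(\Zb_\ell)$. The factor $\Phi_S$ is supported on the big cell, and $\Phi_S(w_cn(b))=\lambda(c)\check1_U(b)$. Here $\check1_U$ is the inverse Fourier transform of the characteristic function of $U$. The Poincar\'e series
\begin{equation}\label{eq:poincare}
P(\tau;\eta):=\sum_{\gamma\in n(\Qb)\backslash\SL_2(\Qb)}\Phi(\gamma)\,\big(k_\eta(v)q^{-1}\big)\big|_1\gamma
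\end{equation}
converges rapidly, and its level is supported on $S$. At each cusp it is the sum of a rapidly decreasing function and an algebraic principal part that does not depend on $\eta$.

\begin{prop}\label{prop:match}
Let $U_L\subset L_S^\times$ be compact and open, with $\Nm U_L\subset U$. There is a $\Qbar$-valued $\phi$ such that $\alpha:=\Theta_L(\phi)$ has the following properties.
\begin{enumerate}
\item It is invariant under $\Gamma(\nf)$ for an ideal $\nf$ supported on $S$, and $\alpha_\nu=0$ for $\nu\notin U_L$.
\item If $\nu\in U_L$ is admissible and $\nu_2,\nu_3>0$, then
\[
\alpha_\nu=d\Big[P_{\Nm\nu}\Big(\frac{y_1}{\nu_2\nu_3};\ \nu_2y_2,\ \nu_3y_3\Big)\Big].
\]
The function in brackets tends to zero along every ray $ty$ as $t\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Poisson summation in \eqref{eq:poincare} shows that $P_n$ vanishes for $n\notin U$. For $n\in U$ with $n^S$ integral it gives
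\begin{equation}\label{eq:Pn}
P_n(v;\eta)=\sum_{c}\frac{\lambda(c)K(n,c)}c\int_{\Im\tau=v}\ebf\Big(\frac1{c^2\tau}-n\tau\Big)\,k_\eta\Big(\frac v{c^2|\tau|^2}\Big)\frac{d\tau}\tau .
\end{equation}
Here $c\ne0$ runs over the $S$-integers, and
\[
K(n,c):=\prod_{\ell\notin S}\ \sum_{t\in(\Zb_\ell/c)^\times}\psi_\ell\big(-(t-t^{-1}n)/c\big).
\]
The decay of $k_\eta$ gives $P_n(tv;t\eta)=O(e^{-\delta t^3})$.

Outside $S$, let $\phi$ be the characteristic function of the integral points. At $S$, put
\[
\phi_S(c,cb):=\lambda'(c)\,\psi_S(c^2\Nm b)\,\check1_{U_L}(b),
\]
where $\lambda'$ has the same support as $\lambda$. Then $\phi$ is fixed by a congruence subgroup of $\SL_2(\Oc_L)$ with level supported on $S$. It is also fixed by the totally positive units that are close to $1$ at $S$. This gives the invariance in (1).

Let $\Psi_L(\tau;c,x)$ be the archimedean factor in \eqref{eq:thetaL}. For $c\ne0$ we have
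\[
\Psi_L(\tau;c,cb)=\ebf(c^2\Nm b)\,\Psi_L(\tau+b;c,0).
\]
We apply Poisson summation in $b\in L$. The finite places contribute
\[
\int\phi(c,cb)\,\psi(-c^2\Nm b-\Tr\nu b)\,db,
\]
which vanishes for $\nu\notin U_L$. For admissible $\nu\in U_L$, Lemma \ref{lem:kloost} evaluates it. By the product formula, the factor $\prod_{\ell\notin S}\eta^k\ell^k$ of that lemma is $|c|$ times a locally constant function of $c\in\Qb_S^\times$. Here we use that the discriminant of $L$ is positive. So we can choose $\lambda'$ to make the integral equal to $C\lambda(c)|c|K(\Nm\nu,c)$, for any given $C\in\Qbar^\times$.

At infinity, the integral over $b_2$ and $b_3$ is $c^{-2}$ times a Fourier transform of $\Psi_L(\tau;c,(0,x_2,x_3))$ in $(x_2,x_3)$. This is the action of $w_1$ in the first variable. By Proposition \ref{prop:modular}, the integral therefore equals a fixed root of unity times
\[
c^{-2}\tau_1^{-1}\,\Psi_L\big(-1/\tau_1,\tau_2,\tau_3;\ 0,\ (c,-\nu_3/c,-\nu_2/c)\big).
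\]
With $m=\nu_2\nu_3/c^2$ and $\eta=(\nu_2y_2,\nu_3y_3)$, the definitions give
\[
\Psi_L\big(\tau;0,(c,-\nu_3/c,-\nu_2/c)\big)=-2\sgn(c)\,\ebf(-m\tau_1+\nu_2\tau_2+\nu_3\tau_3)\,\db k_\eta(my_1).
\]
In the remaining integral over $b_1$, substitute $\tau_1=\nu_2\nu_3\tau$. This gives the integral in \eqref{eq:Pn}, and (2) follows for a suitable $C$.
\end{proof}

Let $g_P$ be the orthogonal projection of $\xi_1P$ to $\mathcal S(f^c)$. It depends only on the principal part of $P$.

\begin{lemma}\label{lem:nonzero}
We can choose $\lambda$ and $U$ such that $U$ consists of cubes, $U\subset r\Zb_S^\times$ for an $S$-unit $r>0$, and
\[
g_P=\sum_{n>0,\ -n\in U}\overline{w_0\,a(n^S)}\,q^n\ne0
\]
for a constant $w_0$.
\end{lemma}

\begin{proof}
Let $\pi=\bigotimes\pi_\ell$ be the finite part of the representation generated by $f^c$. The coefficient of $q$ is a Whittaker functional $\bigotimes\mathcal W_\ell$ on $\pi$. Unfolding shows that for $g\in\pi$, the product $(g,\xi_1P)$ is a non-zero multiple of
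\[
\int_{n(\Af)\backslash\SL_2(\Af)}\Phi(k)\,\mathcal W(\pi(k)g)\,dk .
\]
For the spherical vectors, the local factors outside $S$ are $1$.

For $\ell\in S$ there is a vector $g_\ell$ of compact support in the Kirillov model with $\mathcal W_\ell(\pi_\ell(w_1)g_\ell)\ne0$. Otherwise $\mathcal W_\ell\circ\pi_\ell(w_1)$ would be invariant under $n(\Qb_\ell)$. It is also invariant under an open group of lower unipotent matrices, so it would be invariant under $\SL_2(\Qb_\ell)$, which is false. Take $-U$ to be the support of $\bigotimes_{\ell\in S}g_\ell$, and let $\lambda$ be the characteristic function of a small neighbourhood of $1$. Then $g_P\ne0$.

Shrinking $U$ amounts to sieving the Fourier expansion of $P$, so we can make $U$ arbitrarily small while keeping $g_P\ne0$. Right translation of $\Phi_S$ by a diagonal matrix also keeps $g_P\ne0$, and it multiplies $U$ by an arbitrary square. So we may assume that $U$ consists of cubes. Shrinking $U$ once more gives the stated form of $g_P$.
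\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:trans}}\label{sec:proofmain}

Let $\pf$ be the prime of $L$ below $\Pk$. Put $e=1$ if $a(p)=0$, and $e=0$ otherwise. Choose $S$ as in Section \ref{sec:fourier} with $p\notin S$, and so large that the primes above it generate the narrow class group of $M$. We also put into $S$ a prime whose Frobenius is a double transposition. Then every non-trivial self-twist of $\varrho_L$ is non-trivial on the elements of norm one in $L_S^\times$.

Take $\lambda$ and $U$ from Lemma \ref{lem:nonzero}. Since cubes are norms, we can choose a non-empty $U_L$ with $\Nm U_L\subset U$ and
\begin{equation}\label{eq:signs}
\chi_S(\nu)=\chi(\pf)^e\qquad\text{for all }\nu\in U_L\text{ and all self-twists }\chi\text{ of }\varrho_L .
\end{equation}
In particular $\chi_{M,S}=1$ on $U_L$. Let $\alpha$ be the form from Proposition \ref{prop:match}. Take $\nf=(N')$ supported on $S$ and so divisible that it is a level for $\alpha$, $P$ and $f$, and that $U_L$ is stable under multiplication by the elements congruent to $1$ modulo $\nf$.

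\subsection{Applying Hecke operators}
We use the operators
\[
\Pc_L=\prod_i(T_{\varpi_i}-\lambda_i),\qquad\Pc=\prod_i(T_{\ell_i}-\lambda_i),
\]
where $\varpi_i\equiv1\bmod\nf$, the $\ell_i=\Nm\varpi_i$ are distinct primes different from $p$, and the $\lambda_i\ne a(\ell_i)$ are algebraic. By Lemma \ref{lem:artin}(1) we can arrange that $\lambda_1=2$. We can also arrange that $\Pc_L$ and $\Pc$ kill all harmonic cuspidal eigenforms of level $\nf$, except those attached to twists of $\varrho_L$ and $\varrho$ respectively.

Replace $\alpha$ by $\Pc_L\alpha$, and $P$ by $\Pc P$. This multiplies $w_0$ by a non-zero number. From now on, admissible elements are required to be prime to the $\ell_i$. By \eqref{eq:hecke}, Proposition \ref{prop:match} remains true. By Theorem \ref{thm:cubic}, the form $\alpha$ is of algebraic type.

\subsection{The Poincar\'e series}
Apply Lemma \ref{lem:hodge} to $\db P$. It gives a harmonic Maass form $H$ with shadow $g_P$ and algebraic principal part, such that $P(\cdot\,;\eta)-H$ is $L^2$-smooth for all $\eta$. By unfolding, $P(\cdot\,;\eta)-P(\cdot\,;\eta')$ is orthogonal to the holomorphic cusp forms. So we can subtract a cusp form from $H$ to make $P(\cdot\,;\eta)-H$ orthogonal to them for all $\eta$. For $n\in U$, Lemma \ref{lem:mean} and \eqref{eq:hmf} now give, as $v\to0$,
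\begin{equation}\label{eq:Pasym}
\begin{cases}
P_n(v;\eta)=w_0\,a(n^S)\log v+O(1)&\text{if }n<0,\\
P_n(v;\eta)\text{ is bounded, with mean }c_H(n)&\text{if }n>0.
\end{cases}
\end{equation}

The forms $H_U$ and $\tilde f(r\tau)_U/\log\varepsilon$ both have algebraic principal parts. Pairing them with the cusp form $g_P/\overline{w_0}$, which has algebraic coefficients, shows that
\[
w:=\tfrac12w_0\log\varepsilon\in\Qbar^\times .
\]
So the weakly holomorphic form in \eqref{eq:sieve} has algebraic principal part. Hence there is a holomorphic elliptic modular form $\sum b_1(n)q^n$ of weight one with
\begin{equation}\label{eq:cH}
c_H(n)\equiv w_0\,c(n^S)+b_1(n)\pmod{\Qbar}\qquad(n\in U,\ n>0).
\end{equation}

\subsection{The cohomology class of $\alpha$}
By Lemma \ref{lem:hodge} we have $\alpha=\alpha_0+\db G_1$, with $\alpha_0$ harmonic and $G_1$ $L^2$-smooth. Only twists of $\varrho_L$ occur in $\alpha_0$. So on the $\nu$ that are negative at the place $j$, its coefficients have the form $w_j(\nu)a_L(\nu^S)$, with $w_j$ locally constant on $L_S^\times$. Harmonic projection commutes with translations, so we may take $w_j$ supported on $U_L$.

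If $\nu\in U_L$ and $a_L(\nu^S)\ne0$, then $\chi_M$ is trivial on $\nu^S$ and on $\nu$ at $S$. So it is trivial on $\nu$ at infinity, which means that $\nu_2\nu_3>0$. Thus only $j=1$ occurs.

Now let $\nu\in U_L$ be admissible, with signs $(-,+,+)$. The function $G_{1,\nu}$ is bounded as $y_1\to0$. Comparing the coefficients of $\log y_1$ in \eqref{eq:harm}, Proposition \ref{prop:match} and \eqref{eq:Pasym}, we get $w_1(\nu)a_L(\nu^S)=w_0\,a_L(\nu^S)$. By Lemma \ref{lem:artin}(2), any $\nu$ with $a_L(\nu^S)\ne0$ can be approximated at $S$ by admissible elements with the same signs and the same property. Therefore
\begin{equation}\label{eq:alpha0}
\alpha_0\text{ has the coefficients }w_0\,a_L(\nu^S)\text{ for }\nu\in U_L\text{ with signs }(-,+,+),
\end{equation}
and all its other coefficients vanish.

\subsection{A binary theta function in the same class}
Let $\mathcal A$ be a set of representatives for the $S$-units $a$ of $L$ with $a_2,a_3>0$, modulo norms of $S$-units of $M$. It is finite, and by our choice of $S$ we may take its elements totally positive. Write $\varphi(x^S)=\sgn(x_+)\varphi_S(x)$ for $x\in M^\times$, where $\varphi_S$ is a character of $M_S^\times$.

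For $a\in\mathcal A$, consider the valuation vectors of the elements $x\in M_S^\times$ with $axx'\in U_L$. They fall into finitely many orbits under the $S$-units of relative norm one. Choose one vector in each orbit, and let $C_a$ be the compact open set of those $x$ that have one of the chosen vectors. Let $\phi_a$ be equal to $w\varphi_S1_{C_a}$ at $S$, and to the characteristic function of the integers elsewhere. It is odd and invariant under $\varepsilon$.

Let $\nu\in U_L$ with $\nu_2,\nu_3>0$. Every ideal $\Ak$ of norm $\nu^S$ equals $x^S$ for some $a\in\mathcal A$ and $x\in C_a$ with $axx'=\nu$. Here $a$ is unique, and $x$ is unique up to $\pm\varepsilon^{\Zb}$. So
\begin{equation}\label{eq:count}
\sum_{a}\ \sum_{\substack{x\bmod\varepsilon^{\Zb}\\ axx'=\nu}}\phi_a(x)\sgn(x_+)=2w\,a_L(\nu^S).
\end{equation}

For $t\in\Rb$ put
\[
\Theta_t:=\sum_a\sum_{x\in M}\phi_a(x)\,\ebf(\Tr axx'\tau)\,\db\erf\big(\sqrt{\pi a_1y_1}\,(e^tx_+-e^{-t}x_-)\big).
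\]
This is a sum of forms $\Theta_z$ for anisotropic planes, so $\Theta_0$ is of algebraic type. Moreover $\Theta_t-\Theta_0$ has an $L^2$-smooth primitive, and $\Theta_t$ has period $\log\varepsilon$ in $t$. Unfolding its average over a period leads to the integral
\[
\int_\Rb\sqrt{a_1y_1}\,(e^tx_+-e^{-t}x_-)\,e^{-\pi a_1y_1(e^tx_+-e^{-t}x_-)^2}dt .
\]
This vanishes for $\nu_1>0$, and it equals $\sgn(x_+)e^{4\pi\nu_1y_1}$ for $\nu_1<0$. By \eqref{eq:count} and \eqref{eq:alpha0}, the average of $\Theta_t$ is $\alpha_0$. Hence
\begin{equation}\label{eq:G}
\alpha-\Theta_0=\db G\qquad\text{with $G$ $L^2$-smooth.}
\end{equation}

Put $s(x):=\log|x_+/x_-|$, so that $s(\varepsilon x)=s(x)+2\log\varepsilon$. For $\nu\gg0$ we have $\Theta_{0,\nu}=dR_\nu$, where
\[
R_\nu(y):=-\sum_a\sum_{axx'=\nu}\phi_a(x)\sgn(x_+)\sgn(s(x))\,\erfc\Big(2\sqrt{\pi\nu_1y_1}\,\Big|\sinh\frac{s(x)}2\Big|\Big).
\]
For $y_1=e^{-t}$, the last factor is $\erfc(\sqrt{\pi\nu_1}\,e^{(|s(x)|-t)/2})$, up to errors whose sum tends to zero. Consider an orbit of $\varepsilon^{\Zb}$ that contains an element $x$ with $0<s(x)<2\log\varepsilon$. Averaging over a period in $t$ shows that the sum of $\sgn(s)\erfc(\cdots)$ over this orbit has mean $1-s(x)/\log\varepsilon$. An orbit that contains an element with $s(x)=0$ contributes zero. So modulo $\Qbar$, the mean of $R_\nu$ is the left side of \eqref{eq:count} with the extra factor $s(x)/\log\varepsilon$.

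For a prime $\mathfrak Q$ of $M$, choose $h$ and $x$ with $\mathfrak Q^h=(x)$, and put $\vartheta(\mathfrak Q):=s(x)/h$. Extend $\vartheta$ additively to all ideals. Modulo $\Qb\log\varepsilon$ we have $\vartheta((x))\equiv s(x)$ and $\vartheta(\mathfrak Q')\equiv-\vartheta(\mathfrak Q)$.

The difference $\vartheta((x))-\vartheta(x^S)$ is a locally constant function on $C_a$ that is invariant under $\varepsilon$. Its contribution to the mean is the $\nu$-th coefficient of a sum of theta functions $\Theta_{z,\varepsilon z}$. These are holomorphic, because $\Theta_z=\Theta_{\varepsilon z}$ for Schwartz functions that are invariant under $\varepsilon$. So there is a holomorphic Hilbert modular form of weight one, with coefficients $b_2(\nu)$, such that
\begin{equation}\label{eq:Rmean}
\text{mean of }R_\nu\equiv w_0\sum_{\Nm_{M/L}\Ak=\nu^S}\varphi(\Ak)\vartheta(\Ak)+b_2(\nu)\pmod{\Qbar}.
\end{equation}

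\subsection{Comparing the two limits}
Let $\nu\in U_L$ be admissible and totally positive, and let $Y$ be a direction as in Lemma \ref{lem:exact}. By \eqref{eq:G} and Proposition \ref{prop:match},
\[
G_\nu(y)=G_\nu(\infty Y)+P_{\Nm\nu}\Big(\frac{y_1}{\nu_2\nu_3};\nu_2y_2,\nu_3y_3\Big)-R_\nu(y).
\]
We take the means in $y_1,y_2,y_3$. On the left we use Lemma \ref{lem:mean}. On the right we use Lemma \ref{lem:exact}, then \eqref{eq:Pasym} with \eqref{eq:cH}, and then \eqref{eq:Rmean}. Put
\[
\Delta(\af):=c(\Nm\af)-\sum_{\Nm_{M/L}\Ak=\af}\varphi(\Ak)\vartheta(\Ak),
\]
and let $\Lc:\Cb\to\Qbar$ be any $\Qbar$-linear map with $\Lc(\log\varepsilon)=0$. Dividing by $w_0$ and applying $\Lc$, we obtain
\begin{equation}\label{eq:key}
\Lc\Delta(\nu^S)=b(\nu)+b'(\Nm\nu).
\end{equation}
Here $b$ and $b'$ are the coefficients of holomorphic forms of weight one over $L$ and over $\Qb$, of some level. The theorem says that $\Lc\Delta(\pf)=0$ for all such $\Lc$.

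By \eqref{eq:signs} and Lemma \ref{lem:artin}(2), there is an admissible $\nu_0\gg0$ in $U_L$ with $\nu_0^S=\pf^e\af$, where $\af$ is prime to $p$ and $a_L(\af)\ne0$. Write $b$ and $b'$ as finite sums of pure tensors in automorphic representations $\pi_j$. Put $\beta=\varphi(\Pk)$ and $\beta'=\varphi(\Pk')$. Let $\mu\gg0$ generate a power $\pf^h$, where $\beta^h=\beta'^h=1$. We take $\mu$ sufficiently close to $1$ at the other primes that divide $p$ or the levels or lie above $S$.

Now put $\nu=\nu_0\mu^k$ in \eqref{eq:key}. The sum over $\Ak$ in $\Delta$ satisfies the same relations \eqref{eq:leibniz} as $c$. So the left side is
\begin{equation}\label{eq:left}
\Lc\Delta(\pf)\,a_L(\af)\,\dot a(p^{e+hk})+\Lc\Delta(\af)\,a(p^{e+hk}).
\end{equation}
For large $k$, the asymptotics of the Kirillov model show that the right side is a linear combination of terms $z^k$ and $kz^k$. A term $kz^k$ occurs only if the local component of $\pi_j$ at $\pf$, or at $p$, is induced from two equal characters.

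If $\beta=\beta'$, then $a(p^n)=(n+1)\beta^n$ and $\dot a(p^n)=\binom{n+2}3\beta^{n-1}$. The coefficient of $k^3$ gives $\Lc\Delta(\pf)=0$.

Suppose that $\beta\ne\beta'$. Then \eqref{eq:left} is a linear polynomial in $k$, with slope
\[
\Lc\Delta(\pf)\,a_L(\af)\,h\,\frac{\beta^{e+1}+\beta'^{e+1}}{(\beta-\beta')^2}.
\]
By our choice of $e$, the fraction is not zero. The slope is also a finite sum $\sum s_j(\nu_0)$, over those $\pi_j$ whose local component is induced from two equal characters. Since $\beta\ne\beta'$, none of the corresponding Artin representations $\sigma_j$ over $L$ is a twist of $\varrho_L$.

Let $\varpi\gg0$ be a further prime element of degree one that is close to $1$ at all primes considered so far. Replacing $\nu_0$ by $\nu_0\varpi$ multiplies the slope by $a_L((\varpi))$, and it multiplies $s_j$ by the trace of $\sigma_j$ at $(\varpi)$. By Lemma \ref{lem:artin}(1), we can choose $\varpi$ so that these two numbers differ for a given $j$. In this way we eliminate the $s_j$ one at a time, and we find that $\Lc\Delta(\pf)=0$. This proves Theorem \ref{thm:main}. \qed

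\subsection{Proof of Corollary \ref{cor:trans}}
Let $H$ be the harmonic completion of the given form, and suppose that the $c_H(n)$ span a finite dimensional space over $\Qbar$. Hecke operators and sieving preserve this property. By Lemma \ref{lem:artin}(1), we may assume that $\xi_1H$ is a non-zero element of $\mathcal S(f^c)$. Then \eqref{eq:sieve} holds for some non-empty $U$ and some $w_0\ne0$. The coefficients of a weakly holomorphic form span a finite dimensional space. Hence so do the $c(n)$, for $n$ in some primitive residue class.

There are infinitely many primes $p$ whose Frobenius is a double transposition. For these, $a(p)=0$ and $\varphi(\Pk')=-\varphi(\Pk)$. The representation $\varrho$ has no non-trivial self-twist. So for large $p$, Lemma \ref{lem:artin}(2) gives a prime $m\neq p$ with $a(m)\ne0$ such that $pm$ lies in the residue class. By \eqref{eq:leibniz} and Theorem \ref{thm:main}, the number $c(pm)$ is a non-zero algebraic multiple of $\log|(x/x')_+|$ modulo $\Qbar\log\varepsilon$.

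The elements $x/x'$ for different $p$ and the unit $\varepsilon$ are multiplicatively independent. By Baker's theorem \cite{Ba75}, their logarithms are linearly independent over $\Qbar$. This is a contradiction. \qed

\end{document}
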